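# Belyi surfaces are exponentially dense in moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many equilateral triangles are needed to build a surface within Teichmüller distance $\varepsilon$ of a given closed Riemann surface of genus $g$? In the thick part of moduli space, the best known bound was $O(g\varepsilon^{-2})$. We prove the bound $O(g\log(1/\varepsilon))$, extend it to all of moduli space, and show that it is optimal in every unit ball up to an absolute constant. We also count the curves of bounded Belyi degree, up to the constant in the exponent. The proof iterates a correction principle of Bishop and Rempe through dyadic scales, at bounded cost per scale.

## 1. Introduction

Let $\mathcal M_{g,n}$ be the moduli space of closed Riemann surfaces of genus $g$ with $n$ labelled marked points, where $d=3g-3+n\ge1$. Give it the Teichmüller metric $d_T=\frac12\log K$, with closed balls $B(X,r)$. Throughout, $c$ and $C$ denote positive **absolute** constants. In particular, they do not depend on $g$ or $n$.

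A *triangulated surface* is a closed oriented surface glued from unit equilateral triangles, with its marked points among the vertices. It is naturally a Riemann surface. Let $\mathcal B(T)\subset\mathcal M_{g,n}$ be the finite set of points obtained from at most $T$ triangles, and put
$$N(X,\varepsilon)=\min\{T:\ \mathcal B(T)\cap B(X,\varepsilon)\ne\emptyset\},\qquad \Lambda(X)=\sum_{\ell(\gamma)<1}\frac1{\ell(\gamma)} .$$
The sum is over simple closed geodesics of the hyperbolic surface $X^\circ$ obtained by removing the marked points.

A Belyi function of degree $t$ gives a triangulation with $2t$ triangles, and a triangulation with $T$ triangles gives a Belyi function of degree $3T$. Barycentric subdivision does not change the Riemann surface, so a triangulation can be made simplicial at the cost of a factor $36$. See [VS] and [BR, §2].

### The problem and previous results

Brooks and Makover [BM] asked how triangulated surfaces are distributed in moduli space. Mirzakhani raised the question in her 2010 ICM address; see [V, Question 3] for its history. Density follows from Belyi's theorem [Be], and also from quasiconformal folding [Bi, §15]. The best quantitative results I know are due to Vasudevan [V, Theorems 1.1–1.3]. For $n=0$ she proved
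$$N(X,\varepsilon)\le C(\Lambda(X)+g)\,\varepsilon^{-2},\tag{1}$$
$$\#\big(\mathcal B(T)\cap B(X,1)\big)\le e^{CT}.\tag{2}$$
Estimate (1) is sharp for balls of unit size. It leaves the true rate of density undetermined, even in a fixed genus. We determine that rate.

### New results

**Theorem A.** For every $X\in\mathcal M_{g,n}$ and $0<\varepsilon\le\frac12$,
$$N(X,\varepsilon)\le C\big(\Lambda(X)+d\log(1/\varepsilon)\big).$$
The triangulation can be chosen simplicial, with all vertex degrees at most $C$.

**Theorem B (sharpness).** Let $0<\varepsilon\le\frac12$.

1. Outside a subset of $\mathcal M_{g,n}$ of Weil–Petersson probability at most $\varepsilon^d$, we have $N(X,\varepsilon)\ge c(\Lambda(X)+d\log(1/\varepsilon))$.
2. If $n=0$, then for every $X$, with absolute implied constants,
$$\max_{Y\in B(X,1)}N(Y,\varepsilon)\asymp\Lambda(X)+g\log(1/\varepsilon).$$

The next theorem matches (2) from below, down to exponentially small radii. It counts distinct Riemann surfaces, rather than triangulations.

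**Theorem C.** If $T\ge C(\Lambda(X)+d)$ and $r\ge e^{-cT/d}$, then $\#(\mathcal B(T)\cap B(X,r))\ge e^{cT}$.

**Corollary D.** For $g\ge2$ and $t\ge Cg$, the number of isomorphism classes of genus $g$ curves with a Belyi function of degree at most $t$ lies between $(2g)!\,e^{ct}$ and $(2g)!\,e^{Ct}$.

The upper bound in Corollary D is a routine count, and the new part is the lower bound. For $(g,n)=(0,4)$, Theorem A has a concrete meaning. For every $\lambda\in\mathbb C\setminus\{0,1\}$ and all small $\varepsilon$, some rational Belyi function of degree at most $C\log(1/\varepsilon)$ maps $\{0,1,\infty,\lambda'\}$ into $\{0,1,\infty\}$, where $|\lambda'-\lambda|<\varepsilon$.

We do not find the best constants, and we make no claim about equidistribution of random triangulations.

### Method

Bishop and Rempe [BR] triangulate every non-compact Riemann surface by combining two steps. They triangulate a piece with bounded distortion supported on a set of small area. They then cancel the resulting change of moduli *exactly*, by a deformation in a small disc outside that piece.

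A closed surface has no end towards which this defect can be pushed. We push it instead towards $O(d)$ points, through nested rings. Triangulating the rings of one level causes an error, which we cancel exactly on the rings of the next level. The main work is an estimate, uniform in the genus and the level, showing that each ring needs only boundedly many triangles. After $k$ levels the remaining defect is exponentially small in $k$.

## 2. Standard facts

We use the following properties of quasiconformal maps whose Beltrami coefficients are bounded by a fixed $\beta<1$; see [AIM].

- **(Q1)** Self-maps of the unit disc $\mathbb D$ fixing $0$ are uniformly bi-Hölder. Self-maps of $\mathbb C$ are uniformly quasisymmetric.
- **(Q2)** There is $p=p(\beta)>2$ such that, for $f$ defined on a domain $\Omega$ and a nondegenerate continuum $E\subset\Omega$, we have $\|f_\zeta\|_{L^p(E)}\le C(\beta,E,\Omega)\operatorname{diam}f(E)$.
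- **(Q3)** Suppose the $f_j$ are defined on domains exhausting $\mathbb C$, with $f_j(0)=0$ and $f_j(1)\to a\ne0$. Then a subsequence converges locally uniformly to a quasiconformal map of $\mathbb C$. If the coefficients converge in $L^1_{\rm loc}$, their limit is the coefficient of this map.

On a triangulated surface $S$, fix an isometric complex coordinate $\zeta$ in each triangle, so that Beltrami coefficients are functions. A coefficient $\mu$ defines a Riemann surface $S_\mu$ and a point $[\mu]$ of Teichmüller space $\mathcal T$. Let $Q(\mu)$ be the space of holomorphic quadratic differentials on $S_\mu$, with simple poles allowed at the marked points. For the next facts see [H, R, DE].

- **(T1)** The map $\mu\mapsto[\mu]$ is holomorphic. The cotangent space at $[\mu]$ is $Q(\mu)$, and the Teichmüller norm is dual to $\int|q|$. The derivative in the direction $\nu$ pairs with $q$ as
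$$\langle\nu,q\rangle=\int_S\nu\,\varphi(z)\,z_\zeta^2\,dA(\zeta),$$
where $z$ is a local conformal coordinate of $S_\mu$ and $q=\varphi(z)dz^2$.
- **(T2)** The Bers embedding centred at any point identifies $\mathcal T$ with a domain in a $d$-dimensional complex normed space, lying between the balls of radii $1$ and $3$. By Royden's theorem, $d_T$ is the Kobayashi metric. Hence the Teichmüller norm of a vector $v$ is at least $\|v\|/6$ everywhere, and at most $2\|v\|$ on the ball of radius $\frac12$.
- **(T3)** A $K$-quasiconformal map of hyperbolic surfaces is homotopic to a bi-Lipschitz map with constant depending only on $K$. It changes lengths of closed geodesics by a factor of at most $K$.

There are at most $d$ geodesics in the sum defining $\Lambda$. So (T3) gives
$$\Lambda(Y)+d\le C(\Lambda(X)+d)\qquad\text{if }d_T(X,Y)\le1.\tag{3}$$

We write $\operatorname{avg}_E$ for the mean over $E$ with respect to area.

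**Lemma 1.** Let $\beta<1$ and $\tau>0$, and let $\Delta$ be a unit equilateral triangle centred at $0$. There are $J\in\mathbb N$ and $\delta>0$ with the following property. Suppose $f$ is quasiconformal in the interior of $2^J\Delta$, with $|\mu_f|\le\beta$, and $\operatorname{avg}_{2^J\Delta}|\mu_f-b|\le\delta$ for a constant $|b|\le\beta$. Then, for some $\alpha\ne0$,
$$\sup_\Delta|f-f(0)-\alpha(\zeta+b\bar\zeta)|+\|f_\zeta-\alpha\|_{L^2(\Delta)}\le\tau|\alpha| .$$

*Proof.* Suppose $f_j,b_j$ are counterexamples for $J=j$ and $\delta=8^{-j}$. We may assume $b_j\to b$, $f_j(0)=0$ and $f_j(1)=1+b_j$. The coefficients $\mu_j$ tend to $b$ in $L^1_{\rm loc}$. By (Q3), the functions $u_j=f_j-\zeta-b_j\bar\zeta$ tend to $0$ locally uniformly. They satisfy
$$(u_j)_{\bar\zeta}-\mu_j(u_j)_\zeta=\mu_j-b_j.$$
For a smooth compactly supported $\chi$ equal to $1$ near $\Delta$, this gives
$$\|(\chi u_j)_\zeta\|_2=\|(\chi u_j)_{\bar\zeta}\|_2\le\beta\|(\chi u_j)_\zeta\|_2+o(1).$$
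So the conclusion holds for large $j$ with $\alpha=1$, a contradiction. ∎

## 3. Two triangulation lemmas

Let $\mathcal K$ be a triangulation by Euclidean triangles. On each triangle, let $\mu_{\mathcal K}$ be the coefficient of an orientation-preserving affine map onto a unit equilateral triangle. These maps fit together along edges. So if $\mathcal K$ subdivides $S$, then **$S_{\mu_{\mathcal K}}$ is the triangulated surface with the combinatorics of $\mathcal K$.**

The first lemma is a piecewise linear version of the construction in [BR, §3], with a count of the triangles.

**Lemma 2.** For $\theta>0$ and $\beta_1<1$ there are $\theta'>0$ and $C_0$ with the following property. Let $\Delta$ be a Euclidean triangle with angles at least $\theta$, let $|b|\le\beta_1$, and let $m\in\mathbb N$. Then $\Delta$ has a triangulation $\mathcal K$ such that:

1. there are at most $C_0m^2$ triangles, and all their angles are at least $\theta'$;
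2. the vertices on $\partial\Delta$ divide each side into $m$ equal parts;
3. $\operatorname{avg}_\Delta|\mu_{\mathcal K}-b|\le C_0/m$.

*Proof.* Bounds in this proof depend on $\theta$ and $\beta_1$. Applying $\zeta\mapsto\zeta+b\bar\zeta$ reduces us to $b=0$. Give $\Delta$ a horizontal base and height $m\sqrt3/2$. Let $L_j$ be its horizontal section at height $j\sqrt3/2$, for $0\le j\le m$.

Mark the points dividing $L_0$ into $m$ equal parts. For $j\ge1$, mark the endpoints of $L_j$. Also mark the points of $L_j$ with abscissa in $\mathbb Z+j/2$ that are at distance at least $1$ from both endpoints. The gaps between consecutive marked points are bounded above and below.

Triangulate the strip between $L_j$ and $L_{j+1}$ by sweeping an edge from its left side to its right side. At each step, move one endpoint of the edge to the next marked point on its line. If both endpoints can move, choose one whose next point is leftmost. The horizontal extent of the edge never exceeds the larger of the largest gap and the extents of the two sides of the strip.

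Each triangle therefore has bounded diameter, height $\sqrt3/2$, and a horizontal side of length bounded below. This gives (1), and (2) is clear. In every strip except the lowest, all but boundedly many triangles are equilateral. So the other triangles have total area $O(m)$, while $\Delta$ has area comparable to $m^2$. This gives (3). ∎

The second lemma gives a coarse model of $X$ in which the thin parts are already exactly equilateral.

**Lemma 3.** There are absolute constants $\beta_0<1$ and $L\in\mathbb N$, and a fixed family $\mathcal F$ of functions on the open unit equilateral triangle, bounded by $\beta_0$ and equicontinuous on compact sets, with the following property. Every $X\in\mathcal M_{g,n}$ equals $S_{\mu_X}$ for a simplicial triangulated surface $S$ and a coefficient $\mu_X$ such that:

1. $S$ has at most $C(\Lambda(X)+d)$ triangles, and vertex degrees at most $C$.
2. $S$ contains a possibly empty family of disjoint flat cylinders of circumference $L$, without marked points, each tiled by at least five rows of triangles. Call their triangles *frozen*, except for the two outermost rows at each end. Call all other triangles of $S$ *active*. There are at most $Cd$ active triangles.
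3. $\mu_X$ vanishes on frozen triangles and belongs to $\mathcal F$ on each active triangle.

*Proof.* The area of $X^\circ$ is at most $4\pi d$. By the collar lemma [Bu, Chapter 4], the cusps and the simple closed geodesics of length $\ell<\frac12$ have disjoint embedded neighbourhoods bounded by horocycles or equidistant curves of length $2$. Remove the smaller open neighbourhoods bounded by such curves of length $1$, and call the compact remainder $X_0$. Its boundary curves have constant geodesic curvature at most $1$. On the closed $\frac12$-neighbourhood of $X_0$, the injectivity radius is at least $c$.

*The thick part.* Fix a large integer $L$ and put $h=1/L$. Place $L$ equally spaced points on each boundary curve of $X_0$. Extend them to a maximal $0.9h$-separated subset of that neighbourhood. By maximality, the Delaunay cells near $X_0$ are inscribed in circles of radius at most $0.9h$. Cut them into triangles by diagonals. All sides have length at least $0.9h$, so for small $h$ all angles lie between $25^\circ$ and $130^\circ$.

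The chord between consecutive boundary points is an edge, since the closed disc with that diameter contains no other point of the set. Replace each such chord by the boundary arc, which meets it at angle $O(h)$. Consecutive chords meet at angle $\pi-O(h)$, so each triangle acquires at most one curved side. We obtain a simplicial triangulation of $X_0$ with bounded degrees and, by area, at most $Cd$ triangles.

Parametrize each triangle by the unit equilateral triangle, by coning. That is, map one side, the curved one if there is one, at constant speed. Then map the segments from the opposite vertex to geodesic segments at constant speed.

*Cusps.* A removed cusp together with its marked point is conformally a round disc, with $L$ equally spaced boundary vertices. Cut it into $L$ sectors, parametrized by coning from the centre.

*Collars.* A removed collar is conformally a flat cylinder of circumference $L$ and height $(2L/\ell)\arccos\ell$, with unit-spaced vertices on both boundary circles. Tile it from one end by rows of equilateral triangles, until a strip of height between $1$ and $2$ remains. Fill this strip with $2L$ Euclidean triangles of bounded diameter and unit base, parametrized affinely. The collar receives at most $C/\ell$ triangles, including at least five equilateral rows. These rows form one of the cylinders in (2).

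The parametrizations agree along edges, so they define a quasiconformal homeomorphism $S\to X$. Let $\mu_X$ be its coefficient. The parametrizations come from finitely many fixed compact finite-dimensional families. They are uniformly bi-Lipschitz, and depend smoothly on the parameters and on the point of the open triangle. This gives $\mathcal F$ and $\beta_0$. ∎

## 4. Exact correction on small rings

Fix $X$, and take $S$ and $\mu_X$ from Lemma 3. Let $A$ be the union of the active triangles, and write $\|q\|_A=\int_A|q|$.

The region between an equilateral triangle and its concentric half-size copy consists of three trapezoids. Cut each along a diagonal, obtaining six *ring triangles*. Apply Lemma 2 with $\theta$ their smallest angle and $\beta_1=(1+\beta_0)/2$. The angle bound $\theta'$ gives an absolute $\beta\in(\beta_1,1)$ that bounds all the resulting coefficients $\mu_{\mathcal K}$, whatever $m$ is.

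In this section, $\mu$ is any coefficient on $S$ with $|\mu|\le\beta$, and $q\in Q(\mu)$.

### Sampling quadratic differentials

For a vertex $v$, let $U_v$ be its open star. Let $U_v'$ be the part where the barycentric coordinate of $v$ is at least $\frac14$. Choose a $\mu$-conformal isomorphism $z_v:U_v\to\mathbb D$ with $z_v(v)=0$.

The degrees are bounded, so $(U_v,v)$ is uniformly bi-Lipschitz to $(\mathbb D,0)$. By (Q1) and (Q2), there are absolute $\gamma>0$, $r_0<1$ and $p>2$ such that $z_v$ and its inverse are uniformly $\gamma$-Hölder, and
$$|z_v|\le r_0\ \text{ on }U_v',\qquad\|(z_v)_\zeta\|_{L^p(U_v')}\le C.\tag{4}$$
In this chart $q=\psi_v(z)z^{-1}dz^2$, with $\psi_v$ holomorphic on $\mathbb D$. Cauchy's estimates give
$$M_v:=\max_{|z|\le r_0}\big(|\psi_v|+|\psi_v'|\big)\le C\int_{U_v}|q|.$$

**Lemma 4.** Summing over the vertices of active triangles, $\sum_vM_v\le C\|q\|_A$.

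*Proof.* Each triangle lies in three stars. The stars in question contain only active triangles and triangles of the outermost frozen rows. So it suffices to bound $\int|q|$ over a frozen row of a cylinder $Z$ by $C\int_{A\cap Z}|q|$.

Map $Z$ $\mu$-conformally onto a flat cylinder of circumference $L$, with coordinate $w$. Lift this map and extend it by reflections to a quasiconformal map of $\mathbb C$ commuting with translation by $L$. By quasisymmetry, distances comparable to $1$ remain comparable to $1$. In particular, each row has $w$-area at most $C$.

Write $q=\varphi(w)dw^2$. At each end of $Z$, consider the circle between the first two rows. About every point of its image there is a $w$-disc of radius $c$ inside the image of $A\cap Z$. Hence $|\varphi|\le C\int_{A\cap Z}|q|$ on both circles. By the maximum principle the same bound holds between them. ∎

Subdivide every triangle of $S$ into $s^2$ equilateral *cells*, where $s\ge12$. Let $\Delta_i$, $i\in I$, be the active cells, with centres $p_i$. Each $\Delta_i$ lies in some $U'_{v(i)}$. On $\Delta_i$ we use the notation
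$$z=z_{v(i)},\qquad q=\varphi(z)dz^2,\qquad q_i=\varphi(z(p_i)),\qquad M_i=M_{v(i)}.$$

**Lemma 5.** For a suitable absolute $s$,
$$\|q\|_A\le4\pi\sum_i|q_i|\qquad\text{and}\qquad\sum_iM_i\le C\|q\|_A .$$

*Proof.* On $z(\Delta_i)$ we have $|\psi_{v(i)}|\le|q_i|+Cs^{-\gamma}M_i$. For fixed $v$, the sets $z(\Delta_i)$ with $v(i)=v$ overlap only in measure zero. Since $\int_{\mathbb D}|z|^{-1}dA=2\pi$, we obtain
$$\|q\|_A\le2\pi\sum_i|q_i|+Cs^{-\gamma}\sum_vM_v,$$
with $C$ independent of $s$. By Lemma 4, we can fix $s$ so that the last term is at most $\frac12\|q\|_A$. Each $v$ then equals $v(i)$ for boundedly many $i$, which gives the second inequality. ∎

From now on $s$ is fixed, so $\#I\le Cd$.

### Nested rings

For $k\ge0$ put
$$\Delta_{i,k}=p_i+2^{-k}(\Delta_i-p_i),\qquad R_{i,k}=\Delta_{i,k}\setminus\Delta_{i,k+1},\qquad a_{i,k}=\operatorname{diam}z(\Delta_{i,k}).$$
The ring $R_{i,k}$ consists of six ring triangles, which we say have *level* $k$. Let $e_{i,k}$ be the indicator function of $R_{i,k}$, and put $b_i=\mu_X(p_i)$.

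On $\Delta_{i,1}$ we have $|z|\ge c$, because $z^{-1}$ is Hölder. Therefore
$$|\varphi(z)-q_i|\le CM_ia_{i,k}\quad\text{on }\Delta_{i,k},\qquad k\ge1.\tag{5}$$
Put $\sigma=1-2/p$. Suppose $k\ge1$, $|\nu|\le2$ and $\operatorname{avg}_{\Delta_{i,k}}|\nu|\le\eta$. Rescaling, (Q2) and Hölder's inequality give
$$\int_{\Delta_{i,k}}|\nu||z_\zeta|^2\le C\eta^\sigma a_{i,k}^2.\tag{6}$$

Choose an absolute $\tau$ so small that the conclusion of Lemma 1 implies
$$0.49\le\frac{\operatorname{diam}f(\Delta/2)}{\operatorname{diam}f(\Delta)}\le0.51,\qquad\Big|\int_{\Delta\setminus(\Delta/2)}f_\zeta^2\Big|\ge c\,(\operatorname{diam}f(\Delta))^2.\tag{7}$$
This is possible because, for $f=\zeta+b\bar\zeta$, the ratio is $\frac12$ and $f_\zeta=1$. Take $J$ and $\delta$ from Lemma 1, with $\delta\le1-\beta_0$. By equicontinuity of $\mathcal F$, there is an absolute $k_1\ge1$ such that $|\mu_X-b_i|\le\delta/4$ on every $\Delta_{i,k_1}$.

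Call $\mu$ **admissible** if
$$|\mu|\le\beta\qquad\text{and}\qquad\operatorname{avg}_{R_{i,k}}|\mu-b_i|\le\delta\quad\text{for all }i\in I,\ k\ge k_1 .$$
The admissible coefficients form a convex set. Define
$$W_k(q)=\sum_i|\langle e_{i,k},q\rangle|.$$
This measures how much the moduli can be changed by adding constants on the rings of level $k$.

**Lemma 6.** There is an absolute $k_2>k_1+J$ such that the following hold for all admissible $\mu$, all $q\in Q(\mu)$, all $k\ge k_2$, and all $|\nu|\le2$.

**(a)** $\|q\|_A\le C5^kW_k(q)$.

**(b)** If $\nu$ is supported in $\bigcup_i\Delta_{i,k-1}$, and $\operatorname{avg}_{\Delta_{i,k-1}}|\nu|\le\eta$ for each $i$, then $|\langle\nu,q\rangle|\le C\eta^\sigma W_k(q)$.

**(c)** If $\nu$ is supported in $A$, and $\operatorname{avg}_{\Delta_i}|\nu|\le\eta$ for each $i$, then $|\langle\nu,q\rangle|\le C5^k\eta^{\sigma/2}W_k(q)$.

The essential point is that the bound in (b) does not deteriorate with $k$.

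*Proof.* By admissibility, Lemma 1 applies to $z$ on $\Delta_{i,k}$, after rescaling, for every $k\ge k_1+J$. Also $c\le a_{i,k_1+J}\le2$, since $z^{-1}$ is Hölder. So (7) gives, for $k>k_1+J$,
$$c\,0.49^k\le a_{i,k}\le C\,0.51^k,\qquad a_{i,k-1}\le3a_{i,k},\qquad\Big|\int_{R_{i,k}}z_\zeta^2\Big|\ge c\,a_{i,k}^2 .$$
Put $G=\sum_ia_{i,k}^2|q_i|$ and $H=\sum_ia_{i,k}^3M_i$. By Lemma 5, and since $0.51^3<0.6\cdot0.49^2$,
$$G\ge c\,0.49^{2k}\|q\|_A,\qquad H\le C\,0.51^{3k}\|q\|_A\le C\,0.6^kG .$$
By (5), and (6) with $\nu=1$, we have $W_k(q)\ge cG-CH$. Hence, for $k$ beyond an absolute $k_2$,
$$G+H\le CW_k(q).$$
This proves (a), because $0.49^2>\frac15$. Under the hypotheses of (b), estimates (5) and (6) at level $k-1$ give $|\langle\nu,q\rangle|\le C\eta^\sigma(G+H)$. This proves (b).

For (c), split $\Delta_i$ according to whether $|z|\le t$. On the first part, change variables, using that the Jacobian of $z$ is at least $(1-\beta^2)|z_\zeta|^2$. On the second part, use (4) and Hölder's inequality. We get
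$$\int_{\Delta_i}|\nu||\varphi(z)||z_\zeta|^2\le M_i\int_{\Delta_i}\frac{|\nu||z_\zeta|^2}{|z|}\le CM_i\Big(t+\frac{\eta^\sigma}t\Big).$$
Take $t=\eta^{\sigma/2}$, sum over $i$, and apply Lemma 5 and (a). ∎

The next proposition is a quantitative form of the correction step in [BR, §4], which also rests on Hahn–Banach duality.

**Proposition 7.** Let $k\ge k_2$. Suppose that all the coefficients
$$\mu_{t,x}=\mu+t\nu+\sum_ix_ie_{i,k},\qquad 0\le t\le1,\quad x\in\mathbb C^I,\ \|x\|_\infty<\delta/4,$$
are admissible, and that $|\langle\nu,q\rangle|\le\frac\delta8W_k(q)$ for all $q\in Q(\mu_{t,x})$. Then $[\mu_{1,x}]=[\mu]$ for some $x$ with $\|x\|_\infty<\delta/4$.

*Proof.* The map $F(t,x)=[\mu_{t,x}]$ is smooth. By Lemma 6(a), no nonzero $q$ annihilates all the $e_{i,k}$. So $\partial_xF$ is surjective.

The linear functional $(\langle e_{i,k},q\rangle)_i\mapsto-\langle\nu,q\rangle$ is defined on a subspace of $\ell^1(I)$ and has norm at most $\delta/8$. By Hahn–Banach, at each $(t,x)$ there is $u\in\mathbb C^I$ with
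$$\partial_tF+\partial_xF\cdot u=0,\qquad\|u\|_\infty\le\delta/8 .$$
By surjectivity, this solution extends to a smooth local solution with $\|u\|_\infty<\delta/6$. The equation and the bound are convex conditions on $u$. A partition of unity therefore gives a smooth global solution $u(t,x)$ with $\|u\|_\infty<\delta/6$.

Solve $\dot x=u(t,x)$ with $x(0)=0$. The solution satisfies $\|x(t)\|_\infty\le\delta/6$, so it exists up to $t=1$. Along it, $F$ is constant. ∎

## 5. Proof of Theorem A

**Choice of constants.** We fix four more absolute constants, in the following order.

Choose $\eta_0>0$ so that the factor $C\eta_0^\sigma$ in Lemma 6(b) is at most $\delta/16$. Choose $k_0\ge k_2$ so that $|\mu_X-b_i|\le\eta_0$ on every $\Delta_{i,k_0}$. Choose a positive $\eta_1\le\min(\eta_0,\delta/4)$ so that the factor $C5^{k_0}\eta_1^{\sigma/2}$ in Lemma 6(c) is at most $\delta/16$.

The last constant is an integer $m$. Call a coefficient on a ring triangle *finished* if it equals $\mu_{\mathcal K}$ for a triangulation satisfying (1) and (2) of Lemma 2 with this $m$. We choose $m$ so that:

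- **(i)** on any ring triangle, each constant $|b|\le\beta_1$ is within mean distance $\eta_1$ of a finished coefficient;
- **(ii)** on any ring triangle of level less than $k_0$, the coefficient $\mu_X$ is within mean distance $\eta_1$ of a finished coefficient.

Lemma 2 gives (i) for all large $m$. For (ii), note that the ring triangles of level less than $k_0$ occupy finitely many possible positions in the unit triangle. Cut each into $l^2$ similar pieces, and replace $\mu_X$ on each piece by its value at the centroid. Since $\mathcal F$ is bounded and locally equicontinuous, an absolute $l$ makes the mean error at most $\eta_1/2$. Now let $m$ be a large multiple of $l$, and apply Lemma 2 to each piece with parameter $m/l$.

**Claim.** For each $k\ge k_0$ there is an admissible $\mu_k$ with $[\mu_k]=[\mu_X]$ such that:

- $\mu_k=0$ on the frozen triangles;
- $\mu_k$ is finished on every ring triangle of level less than $k$;
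- $\mu_k=b_i+x_{i,k}$ on $R_{i,k}$, for constants $|x_{i,k}|<\delta/4$;
- $\mu_k=b_i$ on $\Delta_{i,k+1}$.

*The case $k=k_0$.* Let $\mu'$ be $0$ on frozen triangles, $b_i$ on $\Delta_{i,k_0}$, and the finished coefficient from (ii) on each ring triangle of level less than $k_0$. Put $\nu=\mu'-\mu_X$.

Both $\mu_X$ and $\mu'$ remain admissible when we add $\sum_ix_ie_{i,k_0}$ with $\|x\|_\infty<\delta/4$. Indeed, the ring means in the definition are at most $\delta/2$, and $\beta_0+\delta/4\le\beta_1$. By convexity, all the coefficients in Proposition 7 are admissible.

Apply Lemma 6(b) with $\eta_0$ to the part of $\nu$ inside $\bigcup_i\Delta_{i,k_0}$. Apply Lemma 6(c) with $\eta_1$ to the rest. Together they give $|\langle\nu,q\rangle|\le\frac\delta8W_{k_0}(q)$. Proposition 7 now provides $\mu_{k_0}$.

*From $k$ to $k+1$.* On each ring triangle of level $k$, the coefficient $\mu_k$ is a constant of modulus at most $\beta_1$. Replace it by the finished coefficient from (i), and call the result $\mu'$. Then $\nu=\mu'-\mu_k$ is supported in $\bigcup_i\Delta_{i,k}$, and $\operatorname{avg}_{\Delta_{i,k}}|\nu|\le\eta_0$.

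As before, $\mu_k$ and $\mu'$ remain admissible when we add $\sum_ix_ie_{i,k+1}$ with $\|x\|_\infty<\delta/4$. Lemma 6(b) and Proposition 7, both at level $k+1$, provide $\mu_{k+1}$. This proves the claim.

**Stopping at level $k$.** Let $\hat\mu_k$ equal $0$ on $\bigcup_i\Delta_{i,k}$ and $\mu_k$ elsewhere. The frozen cells, the triangles $\Delta_{i,k}$, and the ring triangles of level less than $k$ form a triangulation of $S$. Subdivide each triangle of the first two kinds into $m^2$ equilateral triangles. On the ring triangles, use the triangulations defining the finished coefficients.

Every side is divided into $m$ equal parts. So these subdivisions fit together into a simplicial triangulation $\mathcal K$, with $\mu_{\mathcal K}=\hat\mu_k$. Thus $S_{\hat\mu_k}$ is a triangulated surface with at most
$$C(\Lambda(X)+d)+Cdk$$
triangles. Its degrees are bounded, because the angles of $\mathcal K$ are bounded below and the cone angles of $S$ are bounded above.

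It remains to estimate the distance to $X$. Put $\nu=\hat\mu_k-\mu_k$. Every $\mu$ on the segment from $\mu_k$ to $\hat\mu_k$ satisfies $|\mu|\le\beta$, so Lemma 5 and the Hölder bound $a_{i,k}\le C2^{-\gamma k}$ apply to it. For any measurable planar set $E$ we have $\int_E|z|^{-1}dA\le2\pi\operatorname{diam}E$. Hence, for $q\in Q(\mu)$,
$$|\langle\nu,q\rangle|\le C\sum_iM_i\int_{z(\Delta_{i,k})}\frac{dA}{|z|}\le C2^{-\gamma k}\int_S|q| .$$
By (T1), $d_T([\mu_X],[\hat\mu_k])\le C2^{-\gamma k}$. Taking $k=k_0+\lceil C\log(1/\varepsilon)\rceil$ proves Theorem A. ∎

## 6. Sharpness and counting

The next three lemmas use standard methods. Lemma 8 is in [V] for $n=0$. For related comparisons of combinatorial counts with the size of moduli space, see [GPY, FKM].

**Lemma 8.** For every $X$ and $\varepsilon\le\frac12$, we have $N(X,\varepsilon)\ge c(\Lambda(X)+d)$.

*Proof.* Let $Y$ have a simplicial triangulation with $T$ triangles. Euler's formula gives $T\ge4g-4+2n\ge d$.

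A closed curve of flat length less than $\frac12$ lies in an open star, which is a disc with at most one marked point. A geodesic of length $\ell<1$ has a collar of modulus at least $1/\ell$. Every essential curve in that collar has flat length at least $\frac12$, so by extremal length the collar has flat area at least $1/(4\ell)$. The collars are disjoint, so $\Lambda(Y)\le CT$. Now apply (3). ∎

**Lemma 9.** Let $\operatorname{Vol}$ denote Weil–Petersson volume. For $\varepsilon\le\frac1{12}$,
$$\#\mathcal B(T)\le e^{CT}(2g+n)!,\qquad\operatorname{Vol}B(X,\varepsilon)\le(C\varepsilon)^{2d},\qquad\operatorname{Vol}\mathcal M_{g,n}\ge c^d(2g+n)!.$$

*Proof.* Take a surface with exactly $T$ triangles, and glue them only along a spanning tree of the dual graph. This gives a triangulated $(T+2)$-gon, for which there are at most $4^T$ choices with a distinguished side. The pairing of its sides is a rooted one-face map of genus $g$.

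Choose a spanning tree of this map, which omits $2g$ edges. Walk around the tree, recording first passages along tree edges, second passages, and halves of omitted edges. The resulting word of length $T+2$ in three letters, together with a matching of the $4g$ half-edges, determines the map. There are at most $4^g(2g)!$ matchings, and at most $2^{T+1}n!$ choices of marked vertices. Since $4g\le T+2$, summing over the number of triangles gives the first estimate.

By Cauchy–Schwarz, the Weil–Petersson norm is at most $C\sqrt d$ times the Teichmüller norm. Use the chart (T2) centred at a lift of $X$, and let $\mathbf B$ be the unit ball of its norm. The Teichmüller $\varepsilon$-ball lies in $6\varepsilon\mathbf B$. At each point of $6\varepsilon\mathbf B$, the set $\mathbf B$, viewed in the tangent space, lies in the Weil–Petersson ball of radius $C\sqrt d$. That ball has volume $\pi^d(C^2d)^d/d!\le(\pi eC^2)^d$. Integrating gives the second estimate.

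Finally, write $V_{g,n}=\operatorname{Vol}\mathcal M_{g,n}$. It is known that $V_{g,0}\ge c^g(2g)!$ for $g\ge2$ [ST], and that $V_{g,n+1}\ge c(2g-2+n)V_{g,n}$ [M, Lemma 3.2]. Induction on $n$, starting from $V_{g,0}$, $V_{1,1}$ or $V_{0,3}$, gives the third estimate. ∎

**Lemma 10.** Let $\tilde X\in\mathcal T$ lie over $X$. The projection of $B(\tilde X,1)$ to $\mathcal M_{g,n}$ has fibres of size at most $e^{C(\Lambda(X)+d)}$.

*Proof.* It suffices to count mapping classes that move $\tilde X$ by at most $2$. By (T3), each is represented by a $C$-bi-Lipschitz homeomorphism $f$ of $X^\circ$.

Let $\Gamma$ be the $1$-skeleton of $X_0$ from Lemma 3, together with one arc across each removed collar, joining two vertices. The arc can be taken of length at most $2\log(2/\ell)+1$. So $\Gamma$ is a connected graph with at most $Cd$ edges and total length at most $C(\Lambda(X)+d)$. Moreover $\pi_1\Gamma\to\pi_1X^\circ$ is onto. Hence the homotopy class of $f|_\Gamma$ determines the mapping class.

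The map $f$ sends the vertices of $\Gamma$ into the region where the injectivity radius is at least a fixed $c$. Let $V$ be a maximal $1$-separated subset of that region. Then $\#V\le Cd$, and the preimage of $V$ in the hyperbolic plane is uniformly separated. By area, at most $Ce^\rho$ geodesic paths of length at most $\rho$ run from a given point of $V$ to $V$.

Homotope $f|_\Gamma$ so that vertices go to $V$, and each edge $e$ goes to a geodesic path of length at most $C\operatorname{length}(e)+2$. Choose the image of one vertex. Then choose the images of the edges one at a time, each starting from a vertex already reached. The number of possibilities is at most
$$Cd\prod_eC\exp\big(C\operatorname{length}(e)\big)\le e^{C(\Lambda(X)+d)}.\qquad∎$$

**Proof of Theorem B(1).** By Lemma 8 we may assume $\varepsilon\le\frac1{12}$. The set $\mathcal B(T)$ is empty for $T<d$. So Lemma 9 shows that $N(X,\varepsilon)\le T$ has probability at most $e^{C_1T}\varepsilon^{2d}$, with $C_1$ absolute. Take $T=d\log(1/\varepsilon)/C_1$ and combine with Lemma 8. ∎

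**Proofs of Theorem B(2) and Theorem C.** Suppose that $2\varepsilon\le r\le1$, and that $N(Y,\varepsilon)\le T$ for all $Y\in B(X,1)$. Use the chart (T2) centred at $\tilde X$. By volume, a maximal $18\varepsilon$-separated subset of the norm ball of radius $r/4$ has at least $(r/(72\varepsilon))^{2d}$ points.

These points lie in $B(\tilde X,r/2)$, at mutual Teichmüller distances at least $3\varepsilon$. Each is within $\varepsilon$ of a lift of a point of $\mathcal B(T)$. Those lifts are distinct and lie in $B(\tilde X,r)$. By Lemma 10,
$$\#\big(\mathcal B(T)\cap B(X,r)\big)\ge(r/\varepsilon)^{2d}\,e^{-C(\Lambda(X)+d)}.\tag{8}$$

For Theorem B(2), take $r=1$ and $T=\max_{B(X,1)}N(\cdot,\varepsilon)$. The upper bound on $T$ follows from Theorem A and (3). Lemma 8 gives $\Lambda(X)+d\le CT$. Comparing (8) with (2) then gives $d\log(1/\varepsilon)\le CT$.

For Theorem C, we may assume $r\le1$. Put $\varepsilon=e^{-2c_1T/d}$, with $c_1$ a small absolute constant. If $T/(\Lambda(X)+d)$ exceeds a large absolute constant, then $\varepsilon\le\frac14$. Moreover, Theorem A and (3) give $N(\cdot,\varepsilon)\le T$ on $B(X,1)$. For $r\ge\sqrt\varepsilon=e^{-c_1T/d}$, the right side of (8) is at least
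$$e^{2c_1T-C(\Lambda(X)+d)}\ge e^{c_1T}.\qquad∎$$

**Proof of Corollary D.** The set to be counted contains $\mathcal B(t/3)$ and is contained in $\mathcal B(2t)$. So the upper bound follows from Lemma 9.

Mirzakhani [M] proved that the Weil–Petersson probability of systole less than $s_0$ is comparable to $s_0^2$, for small fixed $s_0$ and large $g$. Decreasing $s_0$ to cover the finitely many remaining genera, we find that $\Lambda\le Cg$ on at least half of $\mathcal M_{g,0}$, for every $g\ge2$. For $t\ge Cg$, Theorem A shows that this half is covered by the balls of radius $\varepsilon=e^{-ct/d}$ about the points of $\mathcal B(t/3)$. By Lemma 9,
$$\#\mathcal B(t/3)\ge(2g)!\,e^{2ct-Cg}\ge(2g)!\,e^{ct}$$
once $t/g$ exceeds an absolute constant. ∎

## References

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

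[Be] G. V. Belyi, Galois extensions of a maximal cyclotomic field, *Izv. Akad. Nauk SSSR Ser. Mat.* 43 (1979), 267–276.

[Bi] C. J. Bishop, Constructing entire functions by quasiconformal folding, *Acta Math.* 214 (2015), 1–60.

[BR] C. J. Bishop, L. Rempe, Non-compact Riemann surfaces are equilaterally triangulable, *Invent. Math.* 244 (2026), 1–43; arXiv:2103.16702.

[BM] R. Brooks, E. Makover, Random construction of Riemann surfaces, *J. Differential Geom.* 68 (2004), 121–157.

[Bu] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.

[DE] A. Douady, C. J. Earle, Conformally natural extension of homeomorphisms of the circle, *Acta Math.* 157 (1986), 23–48.

[FKM] A. Fletcher, J. Kahn, V. Markovic, The moduli space of Riemann surfaces of large genus, *Geom. Funct. Anal.* 23 (2013); arXiv:1202.5780.

[GPY] L. Guth, H. Parlier, R. Young, Pants decompositions of random surfaces, *Geom. Funct. Anal.* 21 (2011), 1069–1090.

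[H] J. H. Hubbard, *Teichmüller Theory and Applications to Geometry, Topology, and Dynamics*, Vol. 1, Matrix Editions, 2006.

[M] M. Mirzakhani, Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus, *J. Differential Geom.* 94 (2013), 267–300; arXiv:1012.2167.

[R] H. L. Royden, Automorphisms and isometries of Teichmüller space, in *Advances in the Theory of Riemann Surfaces*, Ann. of Math. Studies 66 (1971), 369–383.

[ST] G. Schumacher, S. Trapani, Estimates of Weil–Petersson volumes via effective divisors, *Comm. Math. Phys.* 222 (2001), 1–7.

[V] S. Vasudevan, Large genus bounds for the distribution of triangulated surfaces in moduli space, arXiv:2108.07241.

[VS] V. A. Voevodskii, G. B. Shabat, Equilateral triangulations of Riemann surfaces, and curves over algebraic number fields, *Dokl. Akad. Nauk SSSR* 304 (1989), 265–268.
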